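\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue,urlcolor=red]{hyperref}

\newcommand{\C}{\mathbf{C}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\Z}{\mathbf{Z}}
\renewcommand{\P}{\mathbf{P}}
\newcommand{\sD}{\mathcal{D}}
\newcommand{\sH}{\mathcal{H}}
\newcommand{\sL}{\mathcal{L}}
\newcommand{\sN}{\mathcal{N}}
\newcommand{\sW}{\mathcal{W}}
\newcommand{\ind}{{\operatorname{ind}}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Br}{\operatorname{Br}}
\newcommand{\Coker}{\operatorname{Coker}}
\newcommand{\Def}{\operatorname{Def}}
\newcommand{\Spin}{\operatorname{Spin}}

\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{cor}{Corollary}
\theoremstyle{definition}
\newtheorem{defn}{Definition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}
\newtheorem{qn}{Question}

\begin{document}

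\title[$(2,1)$-cycles on hyperk\"ahler varieties]{Indecomposable $(2,1)$-cycles on hyperk\"ahler varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We prove Beilinson's Hodge-$\sD$-conjecture for $(2,1)$-cycles on every projective hyperk\"ahler variety of $K3^{[n]}$ or generalised Kummer type, and show that the indecomposable cycles form a group of infinite rank. There is no genericity assumption. The cycles come from rigid closed chains of rational curves.
\end{abstract}
\maketitle

\section*{Introduction}

For a smooth complex projective variety $X$, put
\begin{gather*}
C^p(X)=CH^p(X,1)\simeq H^{2p-1}(X,\Z(p)),\\
C^p_\ind(X)=\Coker\bigl(CH^{p-1}(X)\otimes \C^*\to C^p(X)\bigr).
\end{gather*}
Kahn identified the torsion of $C^2_\ind(X)$ with the twisted Brauer group $\Br(X)(1)$, and asked whether a surface with $b_2>\rho$ can have no other indecomposable cycles \cite[Th.~1 and Question~1]{kahn}.

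Elements of infinite order are detected by the real regulator
\[r:C^p(X)\to H^{p-1,p-1}(X,\R).\]
A class $\xi\in C^p(X)$ is represented by a sum $\sum(Z_i,z_i)$, where $z_i$ is a rational function on a subvariety $Z_i$ of codimension $p-1$ and $\sum\operatorname{div}(z_i)=0$. For a closed form $\omega$ of complementary bidegree,
\begin{equation}\label{eqreg}
\int_X r(\xi)\wedge\omega=\sum\int_{Z_i}\log|z_i|\,\omega.
\end{equation}

Beilinson's Hodge-$\sD$-conjecture predicts that the image of $r$ spans its target \cite{beilinson,jannsen}. It fails for a very general surface of large degree in $\P^3$ \cite{ms}, and is still expected for varieties defined over $\bar\Q$. Recall that a hyperk\"ahler manifold is \emph{of $K3^{[n]}$ type} if it is a deformation of the Hilbert scheme of $n$ points on a K3 surface. For each $n\ge2$, the projective ones form countably many families of dimension $20$.

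\begin{thm}\label{t1}
Let $X$ be any projective variety of $K3^{[n]}$ type, $n\ge 2$. Then $r(C^2(X))$ spans $H^{1,1}(X,\R)$.
\end{thm}

\begin{thm}[see Theorem \protect{\ref{t3}}]\label{t2}
For $X$ as in Theorem \ref{t1} and $2\le p\le 2n$, the vector space $C^p_\ind(X)\otimes\Q$ has infinite dimension.
\end{thm}

Together with Kahn's theorem, this gives:

\begin{cor}\label{c1}
For such an $X$, of Picard number $\rho$,
\[C^2_\ind(X)\simeq(\Q/\Z)^{23-\rho}\oplus\Q^{(I)}\]
with $I$ infinite, and the regulator $C^2(X)\to H^3_\sD(X,\Z(2))$ has dense image.
\end{cor}

\begin{proof}
The integral cohomology of $X$ is torsion-free and lives in even degrees \cite{markman-int}. Since $C^2(X)/m$ embeds in $H^3(X,\Z/m(2))=0$ \cite[\S1]{kahn}, the group $C^2(X)$ is divisible. Also $\Br(X)\simeq(\Q/\Z)^{23-\rho}$, so the first claim follows from Theorem \ref{t2} and \cite[Th.~1]{kahn}.

The group $H^3_\sD(X,\Z(2))$ is an extension of $H^{1,1}(X,\R)$ by the compact torus $H^2(X,\R/\Z(2))$. The torsion points of this torus are regulators, by compatibility with the Bockstein map $H^2(X,\Q/\Z(2))\to C^2(X)$. Finally $r(C^2(X))$ is a $\Q$-subspace, which is dense by Theorem \ref{t1}.
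\end{proof}

\begin{cor}[see Section \protect{\ref{sgen}}]\label{c2}
The conclusions of Theorems \ref{t1} and \ref{t2} hold for every projective variety of generalised Kummer type. For every Gushel--Mukai fourfold $Y$, the group $r(C^3(Y))$ spans $H^{2,2}(Y,\R)$ and $C^3_\ind(Y)$ has infinite rank.
\end{cor}

The closest earlier result is that of Chen and Lewis \cite{cl}, who proved the Hodge-$\sD$-conjecture for \emph{general} K3 and abelian surfaces. In higher dimension, Collino \cite{collino} constructed infinitely many $(3,1)$-cycles on general cubic fourfolds. Ma and Sato \cite{ma-sato} observed that they yield $(2,1)$-cycles on the variety of lines, and gave explicit indecomposable cycles on the variety of lines of a very general cyclic cubic fourfold. I know of no earlier statement covering all members of a deformation type.

The proof has two steps. We first construct one cycle with nonzero regulator over a small open subset of a period domain. As in \cite{cl}, it lives on a nodal rational curve, and its regulator tends to infinity when the curve breaks. Deforming unramified maps with rational tails is a technique of \cite{bht} on K3 surfaces; see \cite{av,cmp} for rational curves in higher dimension. There, rational curves move in families of dimension at least $2n-2$, and the main point is to find a nodal one which is rigid. This is done in Sections \ref{sloop} and \ref{shilb} by attaching a holonomy to a closed chain of rational curves and making it hyperbolic.

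We then carry this cycle to every $X$ by rational Hodge isometries, which are algebraic by a theorem of Markman \cite{markman}. Multiplying cycles by isogenies is an idea of Nori \cite{nori}, who used it at the generic point. To get infinite rank at a given point we apply Ratner's theorem to Galois conjugates of the isometries; compare \cite{ry}.

\begin{rem}
By Theorem \ref{t3}, a surface $Y$ has $C^2_\ind(Y)$ of infinite rank as soon as it maps to a projective variety of $K3^{[n]}$ type in such a way that the symplectic form pulls back nontrivially. I do not settle Kahn's question for arbitrary complex surfaces, and I do not know that the set $I$ is countable, as a conjecture of Voisin predicts.
\end{rem}

\begin{qn}
Section \ref{sloop} applies to any hyperk\"ahler manifold. Does every deformation type contain a rigid loop in the sense of Definition \ref{dloop}?
\end{qn}

\section{Proof of Theorem \ref{t1}}\label{s1}

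We refer to \cite{beauville,huybrechts} for the following facts. Let $X$ be hyperk\"ahler of dimension $2n$. The Beauville--Bogomolov form $q$ on $H^2(X,\Z)$ satisfies Fujiki's relation $\int\alpha^{2n}=c\,q(\alpha)^n$, where $c>0$ only depends on the deformation type. We use $q$ to identify $H_2(X,\Q)$ with $H^2(X,\Q)$. The Kuranishi space $\Def(X)$ is smooth and its period map is a local isomorphism. If $\beta\neq0$ is a rational $(1,1)$-class, it remains of type $(1,1)$ along a smooth hypersurface $\Def(X,\beta)$, and only its multiples do so along the whole hypersurface. If $q(\beta)>0$, the manifolds $X_t$ for $t\in\Def(X,\beta)$ are projective.

Correspondences have rational coefficients, and the regulator commutes with their action \cite{beilinson,jannsen}. We need two theorems on projective varieties $X,X'$ of $K3^{[n]}$ type.
\begin{itemize}
\item[(A)] Every Hodge isometry $H^2(X,\Q)\to H^2(X',\Q)$ is induced by an algebraic correspondence \cite[Th.~1.1]{markman}.
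\item[(B)] For $h$ ample, the inverse of $h^{2n-2}:H^2(X,\Q)\to H^{4n-2}(X,\Q)$ is induced by an algebraic correspondence $\Lambda$ \cite[Th.~1.1]{cm}.
\end{itemize}

Let $f:\P^1\to X$ be a map of class $\beta\ne0$ such that $f(0)=f(\infty)$, and let $z$ be the coordinate of $\P^1$. By the $\partial\bar\partial$-lemma,
\[R_f(\omega)=\int_{\P^1}\log|z|\,f^*\omega\]
defines a linear form on $\beta^\perp\cap H^{1,1}(X,\R)$. Using harmonic representatives, one sees that $R_f(\omega)$ is continuous in $(X,f,\omega)$. If $X$ is projective, pushing $(\P^1,z)$ forward gives a cycle $\xi_f\in C^{2n}(X)$, and $R_f(\omega)=\int r(\xi_f)\wedge\omega$ by \eqref{eqreg}.

The next proposition is proven in Sections \ref{sloop} and \ref{shilb}.

\begin{prop}\label{p1}
Let $n\ge2$ and $d\in\Q_{>0}$. There exist a manifold $X_0$ of $K3^{[n]}$ type, a curve class $\beta$ with $q(\beta)\in d\,\Q^{*2}$, a nonempty open subset $U$ of $\Def(X_0,\beta)$ and a holomorphic family of maps
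\[f_t:\P^1\to X_t\qquad(t\in U)\]
of class $\beta$, such that $f_t(0)=f_t(\infty)$ and $R_{f_t}\ne0$.
\end{prop}

Let us deduce Theorem \ref{t1}. Choose an ample class $h$ on $X$, and set
\[H=H^2(X,\Q),\qquad V=h^\perp,\qquad G=\Spin(V).\]
The space $V$ has signature $(2,20)$, and $G$ acts on $H$ by fixing $h$. Let $\Omega$ be the domain of oriented positive planes in $V_\R$, let $x\in\Omega$ be the period of $X$, and let $\Omega^+=G(\R)x$ be its connected component.

Apply Proposition \ref{p1} with $d=q(h)$. By Witt's theorem, we may identify $H^2(X_0,\Q)$ isometrically with $H$ so that $\beta$ is a positive multiple of $h$. After shrinking $U$ and composing with an element of $O(V)$, the period map identifies $U$ with an open subset of $\Omega^+$.

By (B), it suffices to show that $r(C^{2n}(X))$ spans $H^{2n-1,2n-1}(X,\R)$. Let $\omega\in H^{1,1}(X,\R)$ be orthogonal to this image. Testing on a decomposable cycle gives $\int\omega h^{2n-1}=0$, that is, $\omega\in V_\R$.

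Let $g\in G(\Q)$ be such that $t=gx$ lies in $U$. Then $g$ is a Hodge isometry $H^2(X,\Q)\to H^2(X_t,\Q)$. By (A), it is induced by a correspondence $Z$. The cycle ${}^tZ(\xi_{f_t})$ belongs to $C^{2n}(X)\otimes\Q$, whence
\begin{equation}\label{eqzero}
R_{f_{gx}}(g\omega)=\int_X r({}^tZ\,\xi_{f_t})\wedge\omega=0.
\end{equation}
Since $G(\Q)$ is dense in $G(\R)$, the left hand side of \eqref{eqzero} vanishes for all $g\in G(\R)$ with $gx\in U$. Fix such a $g$, and multiply it on the right by the elements of $\Spin(x^\perp)\simeq\Spin(20)$. The point $gx$ does not move. If $\omega\neq0$, the vector $g\omega$ runs through a whole sphere of $(gx)^\perp\subset V_\R$, and we get $R_{f_{gx}}=0$. This contradiction shows that $\omega=0$.\qed

\section{Loops of rational curves}\label{sloop}

Here $X$ is a hyperk\"ahler manifold of dimension $2n$ and of any deformation type. We write $\varpi$ for its symplectic form.

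By a \emph{ruled piece}, we mean a smooth locally closed analytic hypersurface $D\subset X$ together with a $\P^1$-bundle $D\to B$. Let $C$ be a fibre. Holomorphic forms on $D$ come from $B$, so $T_C$ lies in the kernel of $\varpi|_D$. Therefore
\begin{equation}\label{eqnormal}
T_D|_C=T_C^\perp,\qquad N_{D/X}|_C\simeq\Omega^1_C.
\end{equation}

Let $C'$ be a fibre of a second ruled piece $D'\to B'$. We say that $C$ and $C'$ \emph{cross} at a common point $y$ if $\varpi(T_yC,T_yC')\ne0$. By \eqref{eqnormal}, this means that $C'$ is transverse to $D$ at $y$, or equivalently that $C$ is transverse to $D'$. In this case $D\cap D'$ is, near $y$, a local section of both bundles. It defines an isomorphism of germs $\tau:B\to B'$, the \emph{transition} at $y$.

\begin{defn}\label{dloop}
Let $C$ be a nodal curve formed by a cycle $C_1,\dots,C_m$ of smooth rational curves, $m\ge3$, and by a chain of smooth rational curves, the \emph{tail}, attached by one end to $C_m$. Put $y_i=C_i\cap C_{i+1}$ for $i\in\Z/m$. A \emph{loop} is a map $f:C\to X$, together with a ruled piece for each component of $C$, such that
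\begin{itemize}
\item each component maps isomorphically onto a fibre of its piece;
\item at each node of $C$, the images of the two branches cross.
\end{itemize}
The \emph{holonomy} of the loop is the differential of $\tau_m\circ\dots\circ\tau_1$, where $\tau_i$ is the transition at $y_i$. The loop is \emph{rigid} if $1$ is not an eigenvalue of its holonomy.
\end{defn}

A loop is unramified, but it need not be injective. Let $\beta=f_*[C]$.

\begin{lemma}\label{ldef}
A rigid loop extends to a family of maps from nodal curves over the germ $\Def(X,\beta)$, in which the node $y_m$ persists.
\end{lemma}

\begin{proof}
We first compute the normal bundle $\sN$ of $f$. At a node, choose coordinates $(u,v,w_1,\dots,w_{2n-2})$ on $X$ such that $D=\{v=0\}$, $D'=\{u=0\}$, and such that the $w_j$ restrict on $D$ and $D'$ to pull-backs of coordinates on $B$ and $B'$ which correspond under $\tau$. The ideal of the two branches is then $(uv,w_1,\dots,w_{2n-2})$.

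The equations $uv$ at the nodes, and the equations of the ruled pieces elsewhere, generate a line subbundle of the conormal bundle. Dually, we get an exact sequence of vector bundles on $C$
\[0\to\sW\to\sN\to\sL\to0.\]
On each component, $\sW$ is the trivial bundle whose fibre is the tangent space to the base of the ruled piece. These bundles are glued by the differentials of the transitions. Thus $H^0(\sW)$ is the fixed space of the holonomy, which is $0$. By \eqref{eqnormal}, $\sL$ has degree $k-2$ on a component carrying $k$ nodes. As $C$ has arithmetic genus $1$, we find $\deg\sN=0$ and $\chi(\sN)=0$.

Let $M\to\Def(X)$ be the deformation space of $f$, where source and target both vary. It is a germ of a relative Douady space, since $f$ embeds $C$ as a local complete intersection in a manifold \'etale over the Kuranishi family. Its relative tangent and obstruction spaces are $H^0(\sN)$ and $H^1(\sN)$ (cf.\ \cite[I.2]{kollar}), so
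\[\dim M\ge\dim\Def(X)+\chi(\sN)=\dim\Def(X).\]
The subspace $M'\subset M$ where $y_m$ persists is given by one equation, hence $\dim M'\ge\dim\Def(X)-1$.

A tangent vector to the central fibre of $M'$ is a section of $\sN$ whose image $s\in H^0(\sL)$ vanishes at $y_m$. Since $\sL$ has degree $0$ on $C_1,\dots,C_{m-1}$, the section $s$ vanishes on these components one after the other. It then has two zeros on $C_m$, where the degree is $1$, so it vanishes there too. It also vanishes along the tail, where all degrees are $\le0$. So $s=0$, and the tangent vector lies in $H^0(\sW)=0$.

It follows that $M'\to\Def(X)$ is a closed embedding of germs. Its image lies in the smooth hypersurface $\Def(X,\beta)$, and fills it for dimension reasons.
\end{proof}

\begin{prop}\label{p2}
Let $f$ be a rigid loop of class $\beta$. Assume that
\begin{itemize}
\item[(i)] some $\mu\in H^{1,1}(X,\R)$ satisfies $\mu\cdot\beta=0$ and $\mu\cdot C_i>0$ for $i<m$;
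\item[(ii)] no subchain of the tail has class proportional to $\beta$.
\end{itemize}
Then, over some nonempty open subset of $\Def(X,\beta)$, there is a holomorphic family of maps $f_t:\P^1\to X_t$ of class $\beta$ with $f_t(0)=f_t(\infty)$ and $R_{f_t}\ne0$.
\end{prop}

\begin{proof}
Put $\Delta=\Def(X,\beta)$. Separate the two branches of the persisting node in Lemma \ref{ldef}. We get a family of maps $f_t:C(t)\to X_t$ from nodal curves of genus $0$, with two sections $0$ and $\infty$ having the same image. They pass through $C_1$ and $C_m$ respectively.

Each node of $C(0)$ cuts this curve in two. If it persisted over all of $\Delta$, both parts would have classes proportional to $\beta$. This is excluded by (i) for $y_1,\dots,y_{m-1}$ and by (ii) for the other nodes. So $C(t)\simeq\P^1$ for $t$ in a dense open subset $\Delta^\circ$.

For $1\le i\le m$, choose a section $e_i$ through a general point of $C_i$. Stabilising with respect to $(0,e_i,\infty)$ gives a map $z_i$ from the total space to $\P^1$, which sends these sections to $(0,1,\infty)$. For $t\in\Delta^\circ$ it is a coordinate on $C(t)$, and
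\[z_{i+1}=s_i(t)z_i,\qquad s_i=z_{i+1}\circ e_i.\]
The function $s_i$ is holomorphic on $\Delta$ and vanishes at $0$. We may assume $|s_i|<1$. We take $z=z_m$, and cut $\log|z|$ into pieces:
\begin{equation}\label{eqlog}
\log|z|=\log^+|z_m|-\log^+|1/z_1|+\sum_{i<m}\chi_i\log|s_i|,
\end{equation}
where
\[\chi_i=\min\Bigl(1,\max\Bigl(0,\frac{\log|z_{i+1}|}{\log|s_i|}\Bigr)\Bigr).\]

Let $\omega_t$ be the harmonic representative, for a smooth family of K\"ahler metrics, of the $(1,1)$-component of $\mu$ on $X_t$. Its class is orthogonal to $\beta$. We integrate \eqref{eqlog} against $f_t^*\omega_t$ and let $t\to0$ in $\Delta^\circ$.

The first two terms of \eqref{eqlog} are continuous on the total space, except for logarithmic singularities along the sections $\infty$ and $0$. Their integrals stay bounded.

Near a point of $C_1\cup\dots\cup C_i$ other than $y_i$, the function $z_i$ is bounded, so $\chi_i\to1$ uniformly. Near a point of $C(0)$ outside $C_1\cup\dots\cup C_i$, the function $1/z_{i+1}$ is bounded, so $\chi_i\to0$ uniformly. Moreover $0\le\chi_i\le1$, and the area of $C(t)$ in an $\varepsilon$-neighbourhood of $y_i$ tends to $0$ with $\varepsilon$, uniformly in $t$. Hence
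\[R_{f_t}(\omega_t)=\sum_{i<m}\bigl(\mu\cdot(C_1+\dots+C_i)+o(1)\bigr)\log|s_i(t)|+O(1).\]
By (i), this tends to $-\infty$.
\end{proof}

\section{A rigid loop on a Hilbert scheme}\label{shilb}

We now prove Proposition \ref{p1}. Let $E$ be an elliptic curve, let $S$ be the Kummer surface of $E\times E$, and put $X_0=S^{[n]}$. Write $[u,w]\in S$ for the image of a point $(u,w)$ which is not $2$-torsion. The surface $S$ contains the following smooth rational curves:
\begin{itemize}
\item the exceptional curves $N_{(a,b)}$ for $a,b\in E[2]$, with $N=N_{(0,0)}$;
\item the strict transforms $P_b$, $Q_a$ and $\Theta$ of the images of $E\times\{b\}$, $\{a\}\times E$ and the diagonal.
\end{itemize}
The curves of the second kind are pairwise disjoint, and each meets four exceptional curves transversally. The two projections induce elliptic fibrations on $S$. The curve $\Theta$ is a section of both, $P_0$ is a section of the first, and $Q_0$ is a section of the second.

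We shall use two types of ruled pieces in $X_0$.
\begin{itemize}
\item[(I)] Let $Z\subset S$ be a smooth rational curve. One point moves along $Z$, while $n-1$ distinct points outside $Z$ stay fixed. The base of the piece parametrises small displacements of the latter points.
\item[(II)] Let $F$ be a smooth fibre of one of the fibrations $\pi$. A divisor of degree $2$ on $F$ moves in its linear system, while $n-2$ distinct points outside $F$ stay fixed. The base parametrises the fibre, the linear system and the other points.
\end{itemize}

Two curves of type (I) with the same fixed points cross wherever the corresponding curves of $S$ meet transversally. Next, let $Z$ be a section of $\pi$. Take a reduced subscheme consisting of $c=Z\cap F$, another point $y\in F$, and $n-2$ points outside $Z\cup F$. The piece of type (II) has local equation $\pi(c)=\pi(y)$ there, so it is transverse to the curve obtained by moving $c$ along $Z$. Thus the two curves cross.

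Suppose that we enter a curve of type (II) along a section $Z$ and leave it along a section $Z'$. The composite of the two transitions is then
\begin{equation}\label{eqtrans}
y\longmapsto y+(Z\cap F_y)-(Z'\cap F_y),
\end{equation}
where $F_y$ is the fibre through $y$. It leaves the other $n-2$ points unchanged.

Recall that $H^2(X_0,\Q)$ is the orthogonal sum of $H^2(S,\Q)$ and the line spanned by the exceptional divisor $\delta$ of the Hilbert--Chow morphism. A curve of type (I) has class $[Z]$. A curve of type (II) has component $[F]$ in $H^2(S,\Q)$, and has positive intersection with $\delta$.

\subsection*{The cycle}
Choose distinct odd primes $l_1,\dots,l_{n-1}$ and a basis $(u_j,w_j)$ of each $E[l_j]$. We call the points $[u_j,w_j]$ the \emph{spectators}. The remaining point, the \emph{carrier}, starts at $N\cap\Theta$.

A \emph{round} for a spectator $[u,w]$ is a chain of eight curves in $X_0$, during which the other spectators do not move. The first four are as follows.
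\begin{enumerate}
\item The carrier moves along $\Theta$ from $N\cap\Theta$ to $[u,u]$.
\item On the fibre $\{u\}\times E$, the divisor $[u,u]+[u,w]$ moves in its linear system to $[u,0]+[u,u+w]$. The carrier is now $[u,0]$ and the spectator is $[u,u+w]$.
\item The carrier moves along $P_0$ to $N\cap P_0$.
\item The carrier moves along $N$ to $N\cap\Theta$.
\end{enumerate}
The last four are obtained in the same way from the new position of the spectator, with the two factors exchanged and $Q_0$ in place of $P_0$. Altogether, the spectator has been moved by
\[\begin{pmatrix}u\\w\end{pmatrix}\longmapsto J\begin{pmatrix}u\\w\end{pmatrix},\qquad J=\begin{pmatrix}2&1\\1&1\end{pmatrix}.\]

At every node, the coordinates of the $j$-th spectator form a basis of $E[l_j]$. So a spectator never lies on one of the rational curves listed above, and two spectators never lie on the same fibre. For the same reason, the two divisors in (2) are reduced and distinct. Hence each curve of a round is of type (I) or (II), it is entered and left at different points, and consecutive curves cross.

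Let $k>0$ be a multiple of the order of $J$ modulo $l_1\cdots l_{n-1}$. Perform $k$ rounds for the first spectator, then $k$ rounds for the second, and so on. The chain closes up into a cycle $C_1,\dots,C_m$, with $m=8k(n-1)$.

Formula \eqref{eqtrans} shows that a round acts by $J$ on all nearby positions of its spectator. The holonomy is therefore a direct sum of $n-1$ copies of $J^k$. Its eigenvalues are $((3\pm\sqrt5)/2)^k\ne1$. The class of the cycle is $k\gamma$, where $\gamma$ does not depend on $k$.

\subsection*{The tail}
Let $b,b'$ be distinct nonzero points of $E[2]$. The divisor
\[\Phi=P_0+N_{(b,0)}+Q_b+N_{(b,b)}+P_b+N_{(b',b)}+Q_{b'}+N_{(b',0)}\]
is a cycle of eight $(-2)$-curves, so it is nef and $\Phi^2=0$. Since $\Phi\cdot N=1$, we have $q(\gamma,\Phi)>0$.

On $C_m$, the carrier moves along $N$ from $N\cap Q_0$ to $N\cap\Theta$. We attach the tail at the third point $N\cap P_0$: starting along $P_0$, the carrier runs $a$ times through the components of $\Phi$, while the spectators stay fixed. For any $a>0$, this gives a rigid loop of class
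\[\beta=k\gamma+a\Phi,\qquad q(\beta)=k^2q(\gamma)+2ak\,q(\gamma,\Phi).\]
Choose an integer $e>0$ with $de^2>q(\gamma)$. Then take $k$ so divisible that
\[a=k\,\frac{de^2-q(\gamma)}{2q(\gamma,\Phi)}\]
is an integer. We get $q(\beta)=d(ke)^2$.

It remains to check the hypotheses of Proposition \ref{p2}. Condition (ii) holds because $\delta\cdot\beta>0$, while the tail does not meet $\delta$. For (i), let $\nu\in H^2(S,\Q)\subset H^2(X_0,\Q)$ be the class of $N_{(b,b')}$. This curve is disjoint from $\Theta$, $P_0$, $Q_0$, $N$ and from the smooth fibres, so $\nu\cdot C_i=0$ for all $i$. It meets $\Phi$ once, on $Q_b$, so $\nu\cdot\beta=a$. If $\alpha$ is ample on $X_0$, the class
\[\mu=\alpha-\frac{\alpha\cdot\beta}{a}\,\nu\]
satisfies (i). This proves Proposition \ref{p1}, and with it Theorem \ref{t1}.\qed

\section{Galois conjugates}\label{sgal}

We return to $X$, $h$, $H$, $V$, $G$ and $x$ as in Section \ref{s1}. If $X$ is defined over a subfield $k_0\subset\C$, the group $\Aut(\C/k_0)$ acts on $C^{2n}(X)$. The purpose of this section is to prove:

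\begin{prop}\label{p3}
Let $\omega\in V_\R$ be a nonzero class of type $(1,1)$, and let $k_0$ be a finitely generated field of definition of $X$. There exist $\zeta\in C^{2n}(X)\otimes\Q$ and $\sigma\in\Aut(\C/k_0)$ such that
\[\int_X r(\zeta^\sigma)\wedge\omega\neq\int_X r(\zeta)\wedge\omega.\]
\end{prop}

We begin by making the family of Proposition \ref{p1} algebraic. Choose $t\in U$ such that $X_t$ has Picard number $1$. After rescaling $h$ by a positive rational number, it is the class of a polarisation of $X_t$. This polarised variety has a locally universal algebraic deformation over a smooth variety $B$, which we identify with $U$ near $t$.

Our maps form a local analytic section of the $B$-scheme of morphisms $f$ from $\P^1$ to the fibres such that $f(0)=f(\infty)$. This section lies in a reduced irreducible component $\sH$, which therefore dominates $B$. The condition $R_f\ne0$ defines a nonempty open subset of $\sH(\C)$. Choose a point $m_0$ of it, lying over $U$, at which $\sH$ is smooth over $B$. Then choose an irreducible locally closed subvariety $M\ni m_0$ which is \'etale over $B$. Over $M$ we have algebraic families of polarised varieties $(X_m,h_m)$ and of maps $f_m:\P^1\to X_m$.

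Let $L\subset H$ be the lattice $H^2(X_{m_0},\Z)$. A \emph{marking} of $m\in M$ is an isometry $\theta:L\to H^2(X_m,\Z)$ with $\theta(h)=h_m$. The marked points form a covering $\tilde M$ of $M$, and the period map $\tilde M\to\Omega$ is a local isomorphism. We put $R_{(m,\theta)}=R_{f_m}\circ\theta$. We shall use two open subsets of $\Omega^+$.
\begin{itemize}
\item Over a neighbourhood $W$ of the period of $m_0$, the period map has a section $s$ with $R_{s(y)}\ne0$ for all $y\in W$.
\item Over some nonempty open $W'$, the space $\tilde M$ is the union of finitely many sections $s_1,\dots,s_e$. Indeed, $M\to O(L,h)\backslash\Omega$ is algebraic by Borel's theorem \cite{borel}. It is quasi-finite, hence finite over a dense Zariski open subset.
\end{itemize}

Fix a prime $l$. Let $\Gamma\subset G(\Q)$ be the stabiliser of $L[1/l]$, and let $K\subset G(\Q_l)$ be the stabiliser of $L\otimes\Z_l$.

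\begin{lemma}\label{lratner}
Let $u\in G(\Q_l)$ be an element whose image in the adjoint group is not a $\Q$-point. Then
\[\{(g,g')\in\Gamma\times\Gamma\mid g'ug^{-1}\in K\}\]
is dense in $G(\R)\times G(\R)$.
\end{lemma}

\begin{proof}
Put $\Q_S=\R\times\Q_l$. We use Ratner's theorem \cite{ratner} in the arithmetic form due to Tomanov \cite{tomanov}. Applied to the lattice $\Gamma^2\subset G^2(\Q_S)$, it says the following. If a subgroup $F$ is generated by one-parameter unipotent subgroups, there is a connected $\Q$-subgroup $P\subset G^2$ with $F\subset P(\Q_S)$, such that the closure of $\Gamma^2F$ is $\Gamma^2P'$ for a subgroup $P'$ of finite index in $P(\Q_S)$.

The group $G$ is simply connected, absolutely almost simple and isotropic. So $G(\R)$ and $G(\Q_l)$ are generated by one-parameter unipotent subgroups, and have no proper subgroup of finite index. Take
\[F=\{(v,uvu^{-1})\mid v\in G(\Q_l)\}.\]
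Then $P_{\Q_l}$ contains the graph of conjugation by $u$. This graph is a maximal connected proper subgroup of $G^2$, and it is not defined over $\Q$. Hence $P=G^2$, and the set
\[\Gamma^2F\cdot(1,u)=\{(gv,g'uv)\mid g,g'\in\Gamma,\ v\in G(\Q_l)\}\]
is dense in $G^2(\Q_S)$. In particular, for nonempty open subsets $O,O'$ of $G(\R)$, we can have $gv\in O\times K$ and $g'uv\in O'\times K$. Then $g\in O$, $g'\in O'$ and $g'ug^{-1}\in K$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p3}]
We may enlarge $k_0$, and so assume that $h$, $M$ and the families over $M$ are defined over it. Put $\Sigma=\Aut(\C/k_0)$. Through \'etale cohomology, each $\sigma\in\Sigma$ induces isomorphisms
\[\sigma_*:H^2(X_m,\hat\Z(1))\to H^2(X_{\sigma m},\hat\Z(1)).\]
They respect the polarisations and the intersection numbers, hence also $q$ by Fujiki's relation. We trivialise the twist by means of $2\pi i$. In the same way, $\sigma$ induces an isometry $u(\sigma)$ of $H\otimes\hat\Z$ which fixes $h$. After a finite extension of $k_0$, every $u(\sigma)$ preserves $\hat L=L\otimes\hat\Z$, and its $l$-component lifts to $G(\Q_l)$.

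The group of these $l$-components is compact. It is infinite: one may specialise $X$ to a number field, and then $H^2(X,\Q_l(1))$ has a nonzero Hodge--Tate weight \cite{faltings}. So it is uncountable. We can therefore fix $\sigma$ such that a lift $u\in G(\Q_l)$ of the $l$-component of $u(\sigma)$ satisfies the hypothesis of Lemma \ref{lratner}.

Let $g,g'\in\Gamma$ be such that
\[gx\in W,\qquad g'x\in W',\qquad g'ug^{-1}\in K.\]
Write $s(gx)=(m,\theta)$. Then $\phi=\theta g:H\to H^2(X_m,\Q)$ is a Hodge isometry. By (A), it is induced by a correspondence $Z$. The conjugate $Z^\sigma$ induces a morphism of Hodge structures $\phi':H\to H^2(X_{\sigma m},\Q)$, and
\[\phi'\circ u(\sigma)=\sigma_*\circ\phi.\]
Thus $\phi'$ is an isometry, $\phi'(h)=h_{\sigma m}$, and
\[\phi'^{-1}H^2(X_{\sigma m},\hat\Z)=u(\sigma)g^{-1}\hat L=g'^{-1}\hat L.\]
The last equality is clear away from $l$, and at $l$ it says that $g'ug^{-1}\in K$. Consequently $\theta'=\phi'g'^{-1}$ is a marking of $\sigma m$, with period $g'x$. So $(\sigma m,\theta')=s_j(g'x)$ for some $j$.

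For $\zeta={}^tZ(\xi_{f_m})$ we have $\zeta^\sigma={}^tZ^\sigma(\xi_{f_{\sigma m}})$, whence
\[\int r(\zeta)\wedge\omega=R_{s(gx)}(g\omega),\qquad\int r(\zeta^\sigma)\wedge\omega=R_{s_j(g'x)}(g'\omega).\]
If the proposition were false, we would get
\[\prod_{j=1}^e\bigl(R_{s(gx)}(g\omega)-R_{s_j(g'x)}(g'\omega)\bigr)=0.\]
By Lemma \ref{lratner} and continuity, this would hold for all $g,g'\in G(\R)$ with $gx\in W$ and $g'x\in W'$. Fix $g'$ and let $g$ run through a coset of $\Spin(x^\perp)$. The nonzero linear form $R_{s(gx)}$ would take at most $e$ values on a sphere of dimension $19$, which is absurd.
\end{proof}

\section{Generalisation}\label{sgen}

Our results pass along correspondences. Write $T(X)\subset H^2(X,\Q)$ for the transcendental part, which is an irreducible Hodge structure.

\begin{thm}\label{t3}
Let $X$ be projective of $K3^{[n]}$ type, $n\ge2$, and let $Y$ be a smooth projective variety. Let $\Psi:H^2(X,\Q)\to H^{2p-2}(Y,\Q)$ be induced by an algebraic correspondence, and assume that $\Psi(H^{2,0}(X))\ne0$. Then
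\begin{itemize}
\item[a)] the real span of $r(C^p(Y))$ contains $\Psi(H^{1,1}(X,\R))$;
\item[b)] $C^p_\ind(Y)\otimes\Q$ has infinite dimension.
\end{itemize}
\end{thm}

Theorem \ref{t2} is the case $Y=X$, $\Psi=h^{p-2}$.

\begin{proof}
Part a) follows from Theorem \ref{t1}. For b), suppose that $C^p_\ind(Y)\otimes\Q$ is spanned by finitely many cycles $\eta_i$.

Assume first that $\rho(X)\le20$. Then $T(X)_\R$ contains a nonzero class $\omega$ of type $(1,1)$. The image of the transpose of $\Psi\Lambda$ is a Hodge substructure of $H^2(X,\Q)$ with nonzero $(0,2)$-part, so it contains $T(X)$. By semisimplicity, some Hodge substructure $T'$ of the cohomology of $Y$ maps isomorphically onto $T(X)$. Let $\omega'\in T'_\R$ map to $\omega$. Since $T'$ is orthogonal to all Hodge classes,
\[\lambda(\eta)=\int_Yr(\eta)\wedge\omega'\]
is a linear form on $C^p_\ind(Y)\otimes\Q$. For $\zeta\in C^{2n}(X)\otimes\Q$, we have
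\[\lambda(\Psi\Lambda\zeta)=\int_Xr(\zeta)\wedge\omega.\]
Let $k_0$ be a finitely generated field of definition for $X$, $Y$, $\Psi$, $\Lambda$ and the $\eta_i$. Then $\Aut(\C/k_0)$ acts trivially on $C^p_\ind(Y)\otimes\Q$. This contradicts Proposition \ref{p3}.

If $\rho(X)=21$, we reduce to a theorem of Spiess. By \cite{si}, there is a K3 surface $S$ with $T(S)$ Hodge isometric to $T(X)$. There is also a product $A$ of two isogenous CM elliptic curves, with an algebraic isomorphism $T(A)\simeq T(S)$. By Witt's theorem, $T(S)\simeq T(X)$ extends to a Hodge isometry $H^2(S^{[n]},\Q)\simeq H^2(X,\Q)$, which is algebraic by (A). Composing, we get a correspondence $\Xi$ from $A$ to $Y$ which is injective on $T(A)$.

Spread $A$, $Y$, $\Xi$ and the $\eta_i$ out over a finitely generated subring $R$ of $\C$, the two varieties being smooth and projective over $R$. For almost all primes $l$, this ring embeds in $\bar\Z_l$ by Noether normalisation. Take such an $l$ which is inert in the CM field, and extend the embedding to an isomorphism $\C\simeq\bar\Q_l$. For $l'\ne l$, the boundary map of the localisation sequence, normalised by the valuation and followed by the cycle class, gives
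\[\partial:C^p(Y)\to H^{2p-2}(Y,\Q_{l'}(p-1)).\]
There is a similar map for $A$, and they commute with $\Xi$.

The map $\partial$ kills the $\eta_i$, and sends decomposable cycles into the span of the algebraic classes of $Y$. Its whole image therefore lies in this span. On the other hand, for a product of two elliptic curves with good reduction over an $l$-adic field, the boundary map from $(2,1)$-cycles to the Picard group of the special fibre has finite cokernel \cite{spiess}. As $A$ has supersingular reduction, $\partial C^2(A)$ spans $H^2(A,\Q_{l'}(1))$. Thus $\Xi(T(A))$ consists of algebraic classes, a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c2}]
Algebraic classes lie in the span of the regulators of decomposable cycles. By Theorem \ref{t3}, it suffices to find $X$ and $\Psi$ such that the relevant cohomology group of $Y$ is the sum of $\Psi(T(X))\ne0$ and of algebraic classes.

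For a K3 surface $S$, take $X=S^{[2]}$. If $Y$ is of generalised Kummer type, there are a K3 surface $S$ and an algebraic correspondence inducing an isomorphism $T(S)\to T(Y)$ \cite[Th.~1.1]{floccari}. This settles the case $p=2$. For infinite rank in higher codimension, compose with a power of an ample class.

Let $Y$ be a Gushel--Mukai fourfold. By \cite{ppz}, a suitable moduli space $X$ of stable objects in its Kuznetsov component is projective of $K3^{[n]}$ type with $n\ge2$, and a quasi-universal family induces an isomorphism $H^{3,1}(Y)\to H^{2,0}(X)$. Take for $\Psi$ the transposed correspondence, composed with $h^{2n-2}$. The orthogonal complement of $\Psi(T(X))$ in $H^4(Y,\Q)$ consists of Hodge classes, and these are algebraic because $Y$ is uniruled \cite{conte-murre}.
\end{proof}

\begin{rem}
The same argument applies to all K3 surfaces, and to all abelian surfaces through their Kummer surfaces. It thus recovers the theorem of \cite{cl}, without the assumption that the surface is general.
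\end{rem}

\end{document}
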